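\documentclass{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\supp}{supp}

\allowdisplaybreaks

\begin{document}

\title[Weak-Strong Uniqueness]{On Weak-Strong Uniqueness for the Einstein-Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorem of Dafermos and DiPerna asserts that an entropy solution of a system of conservation laws with a convex entropy agrees with any classical solution having the same data.
We prove the corresponding statement for the Einstein-Euler equations, up to isometry, with no symmetry or gauge assumption.
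The fluid in the weak solution need only have locally integrable currents and may be measure-valued, while the classical solution may be a gaseous star surrounded by vacuum.
The result is local for H\"older continuous metrics with square integrable connection, and global for Lipschitz metrics.
\end{abstract}

\maketitle

\section{Introduction}

Any weak formulation of an evolution equation raises the following question:
\begin{itemize}
\item[] {\it If the initial data are regular, must every weak solution coincide with the classical one for as long as the latter exists?}
\end{itemize}
This property is called \emph{weak-strong uniqueness}.
Without it, admitting weak solutions would destroy determinism even before any singularity has formed.

In this paper, we answer the question for a self-gravitating perfect fluid in general relativity.
Weak solutions cannot be avoided for this system, since fluids form shocks.

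\subsection{Classical Results}

Consider a system of conservation laws
\[ \partial_t q + \partial_i F^i(q) = 0 \]
with a uniformly convex entropy $H$.
Dafermos \cite{daf} and DiPerna \cite{dip} compared a bounded entropy solution $q$ with a Lipschitz solution $\bar q$ through the \emph{relative entropy}
\[ H(q) - H(\bar q) - H'(\bar q)(q - \bar q) . \]
Its integral obeys a Gr\"onwall inequality in which no derivative of $q$ appears, and weak-strong uniqueness follows.
The method also applies to measure-valued solutions of the Euler equations \cite{bds, bf, gsw}.
The regularity of $\bar q$ matters: in several space dimensions, entropy solutions are in general not unique \cite{cdk}.

\subsection{Results in General Relativity}

Classical solutions of the Einstein-Euler equations were constructed by Four\`es-Bruhat \cite{fb}, and for certain isolated bodies by Rendall \cite{ren}.
Their uniqueness up to isometry is proved by passing to wave coordinates.
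The low regularity versions of this argument in \cite{parl}, and in \cite{chr} for vacuum, compare two solutions which both lie in a Sobolev class of local well-posedness.
Such classes exclude discontinuous fluids.

Solutions with shocks have been constructed under symmetry assumptions.
Groah and Temple \cite{gt} obtained spherically symmetric ones with Lipschitz metrics.
For Gowdy and $T^2$ symmetry, see \cite{blss, lr} and the existence and stability theory of Le~Floch and LeFloch \cite{ll1, ll2, ll3}.
All of these are formulated in coordinates adapted to the symmetry.

The convex entropy of a relativistic fluid was identified by Ruggeri and Strumia \cite{rs}; see \cite{gah} for the associated relative entropy current.
Relative entropy has been used to compare relativistic flows on a common spacetime, for instance in \cite{cl} and, for elastic media, in \cite{lef}.
We know of no earlier weak-strong uniqueness theorem for the coupled Einstein-Euler equations without symmetry, even for a bounded fluid and a Lipschitz metric.

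\subsection{Self-Gravitating Fluids}

Our result can be stated informally as follows.

\begin{theorem}\label{thm.pre}
Consider the Einstein-Euler equations in spacetime dimension $d \geq 3$, with a thermodynamically stable and causal equation of state.
Suppose that the following two solutions have the same Cauchy data:
\begin{itemize}
\item A $C^2$ solution, which either contains no vacuum or describes a polytropic gas with a physical vacuum boundary.
\item An entropy solution, whose metric is H\"older continuous with locally square integrable first derivatives, and whose energy-momentum tensor, particle currents, and entropy current are locally integrable.
\end{itemize}
Then, near each point of the initial hypersurface, the two differ by a diffeomorphism.
If the metric of the entropy solution is locally Lipschitz, then this identification persists for as long as both solutions exist.
\end{theorem}

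The precise statements are Theorems \ref{thm.loc} and \ref{thm.glob}.
They also allow the weak solution to be measure-valued and to carry an additional stress measure satisfying the dominant energy condition.
There are three obstacles to the classical argument:
\begin{itemize}
\item The two spacetimes must first be identified.
Wave coordinates are not available, since on a rough metric they need not be Lipschitz.
\item The gravitational field has no convex energy density.
Its energy becomes positive only after the gauge freedom and the field equations are used.
\item The Euler equations cannot be tested in their usual form.
They contain the product of the connection and the energy-momentum tensor, which lie only in $L^2$ and $L^1$.
\end{itemize}
Section \ref{sec.outline} explains how these are overcome and credits the tools involved.

\subsection{Extensions and Open Problems}

We use H\"older continuity to bound singular integrals uniformly, so the proof does not apply to merely continuous metrics.
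In particular, it does not reach the roughest symmetric solutions of \cite{ll1, ll2, ll3}.
The Lipschitz assumption in the global statement serves only to control the identification at the boundary of its domain, and we expect that it can be relaxed.
It would also be interesting to treat magnetized fluids and elastic media.

\section{Notations and Field Equations}

\subsection{Conventions}

Manifolds are smooth and of dimension $d \geq 3$, and Lorentzian metrics are time-oriented.
We use the following conventions:
\begin{itemize}
\item Coordinates are written $x = (t, x')$, with $t = x^0$, and $m$ is the Minkowski metric.
The symbol $|\cdot|$ is the Euclidean norm of components.
\item A dot denotes contraction, and $\zeta \odot \xi = \zeta \otimes \xi + \xi \otimes \zeta$.
\item A covector $\ell$ is \emph{positive} if $\ell(v) > 0$ for all future causal vectors $v \neq 0$.
\item Gothic letters denote densities, e.g., $\mf{T} = |\det g|^{1/2} T$.
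Integrals are taken with respect to the coordinate measure.
\end{itemize}

\subsection{The Einstein Tensor}

The density of the contravariant Einstein tensor has the coordinate form
\begin{equation}\label{eq.G} \mf{G}(g) = \partial_\mu [ a^\mu(g) \partial g ] + b(g)(\partial g, \partial g) , \end{equation}
where $a^\mu(g)$ is linear, $b(g)$ is symmetric and bilinear, and both depend smoothly on $g$.
As in \cite{getr, lm}, this defines a distribution when $g \in C^0 \cap H^1_{loc}$.
Indeed,
\[ \langle \mf{G}(g), \varphi \rangle = \int \left[ - a^\mu(g) \partial g \cdot \partial_\mu \varphi + b(g)(\partial g, \partial g) \cdot \varphi \right] \]
makes sense for every compactly supported $\varphi \in C^0 \cap H^1$.
All pairings below are understood in this way, after one integration by parts.

Pullback of tensors of class $C^0 \cap H^1$ by diffeomorphisms of class $C^1 \cap H^2$ is jointly continuous in these topologies.
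By mollification, the pairing is therefore invariant under such diffeomorphisms.
We write $\mf{G}'(\bar g)$ for the linearization of \eqref{eq.G} at $\bar g$.

\begin{lemma}\label{thm.bianchi}
Let $\bar g$ be a $C^2$ metric, $X$ a compactly supported $C^2$ vector field, and $h \in H^1_{loc}$ a symmetric $2$-tensor.
Then,
\begin{align}
\label{eq.bianchi} \int \mf{G}(\bar g) \cdot \Lie_X \bar g &= 0 , \\
\label{eq.bianchi_lin} \langle \mf{G}'(\bar g) h, \Lie_X \bar g \rangle + \int \mf{G}(\bar g) \cdot \Lie_X h &= 0 .
\end{align}
\end{lemma}

\begin{proof}
For smooth fields, \eqref{eq.bianchi} is the contracted Bianchi identity, and \eqref{eq.bianchi_lin} is its derivative with respect to the metric.
Both expressions are continuous in $\bar g, X \in C^2$ and $h \in H^1$.
\end{proof}

\subsection{Perfect Fluids}

Consider a fluid with $k \geq 0$ conserved particle species.
Let $\lambda = (\theta, \lambda') \in (0, \infty) \times \R^k$ consist of the temperature and the chemical potentials.
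The equation of state gives the pressure $P(\lambda)$.
The entropy, particle, and enthalpy densities are then
\[ (s, n) = \partial P(\lambda) , \qquad w = \lambda \cdot \partial P(\lambda) , \]
and the energy density is $w - P$.
We assume throughout:
\begin{itemize}
\item[({\bf E})] The function $P$ is nonnegative and $C^1$.
On $\{P > 0\}$ it is smooth, $w > 0$, the Hessian $\partial^2 P$ is positive definite, and
\begin{equation}\label{eq.causal} (\partial P \cdot \dot\lambda)^2 \leq w \, \partial^2 P(\dot\lambda, \dot\lambda) , \qquad \dot\lambda \in \R^{1+k} . \end{equation}
\end{itemize}
Convexity expresses thermodynamic stability, and \eqref{eq.causal} says that sound is not faster than light.
For $\kappa \geq 2$, the following examples satisfy ({\bf E}):
\begin{itemize}
\item {\it Linear pressure laws:} $k = 0$ and $P = \theta^\kappa$.
\item {\it Ideal gases:} $k = 1$ and $P = \theta^\kappa e^{(\lambda' - 1)/\theta}$.
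\item {\it Polytropes:} $k = 0$ and $P = K (\theta - 1)_+^\kappa$, with $K > 0$.
In this case $\theta$ and $s$ are interpreted as the specific enthalpy and the rest mass density, and the vacuum is $\{\theta \leq 1\}$.
\end{itemize}
In the last two, the adiabatic index $\kappa/(\kappa - 1)$ ranges over $(1, 2]$.

If $u$ is the future unit velocity, we describe the state of the fluid by
\[ Y = (\beta, \alpha) = (u/\theta, \lambda'/\theta) . \]
Thus $Y$ ranges over a convex set, the product of the open future cone and $\R^k$.
The energy-momentum tensor, particle currents, and entropy current are
\[ U(g, Y) = (T, N, S) = ( w \, u \otimes u + P g^{-1} , \; n u , \; s u ) . \]
Write $(T v)^\mu = T^{\mu\nu} v_\nu$.
A variation of $Y$ with $g$ fixed gives $\delta\theta = \theta^2 g(u, \delta\beta)$, and so
\begin{equation}\label{eq.gibbs} P \beta = T \beta + \alpha \cdot N + S , \qquad \delta (P \beta) = T \, \delta\beta + \delta\alpha \cdot N . \end{equation}
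Consequently, for arbitrary $C^1$ fields $g$, $Y$ and any $\psi \in C^1_c$,
\begin{equation}\label{eq.offshell} \int \left[ \tfrac{1}{2} \mf{T} \cdot \Lie_{\psi\beta} g + \mf{N} \cdot d(\psi\alpha) + \mf{S} \cdot d\psi \right] = 0 , \end{equation}
since by \eqref{eq.gibbs} the integrand is the density of the divergence of $\psi P \beta$.
No field equation is used in \eqref{eq.offshell}.

\section{The Uniqueness and Cauchy Problems}

\subsection{Weak and Classical Solutions}

At each point, let $\mc{K}(g)$ be the closed convex hull of the set of all $U(g, Y)$.
We call $(M, g, U, \mf{D})$ a \emph{weak solution} if the following hold:
\begin{itemize}
\item The Lorentzian metric $g$ is locally H\"older continuous and in $H^1_{loc}$.
\item The field $U = (T, N, S)$ is in $L^1_{loc}$, and $U \in \mc{K}(g)$ almost everywhere.
\item $\mf{D}$ is a Radon measure with values in symmetric contravariant $2$-tensors, and $\mf{D}(\ell, \ell') \geq 0$ for all continuous positive covector fields $\ell$, $\ell'$.
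\item In the sense of distributions,
\begin{equation}\label{eq.ee} \mf{G}(g) = \mf{T} + \mf{D} , \qquad \partial_\mu \mf{N}^\mu = 0 , \qquad \partial_\mu \mf{S}^\mu \geq 0 . \end{equation}
\end{itemize}
Ordinary entropy solutions are those with $\mf{D} = 0$ and $U = U(g, Y)$.
The closed convex hull accommodates limiting states, such as the vacuum of an ideal gas, as well as averages over Young measures.
By mollification, the first equation in \eqref{eq.ee} may be tested against $C^0_c \cap H^1$, and the others against $C^1_c$.
Hence the definition is invariant under $H^2_{loc}$ diffeomorphisms with H\"older continuous derivative.

We call $(\bar M, \bar g, \bar Y)$ a \emph{classical solution} if $\bar g$ and $\bar Y = (\bar\beta, \bar\alpha)$ are $C^2$, if $\bar U = U(\bar g, \bar Y)$ satisfies $\mf{G}(\bar g) = \bar{\mf{T}}$ and $\partial_\mu \bar{\mf{N}}^\mu = 0$, and if the deformation tensor
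\[ \pi = \tfrac{1}{2} \Lie_{\bar\beta} \bar g \]
satisfies the following condition at the vacuum:
\begin{itemize}
\item[({\bf V})] If $\bar P$ vanishes at some point, then the fluid is a polytrope, and near that point $|\pi(\bar u, \cdot)| \leq C (1 - \bar\theta)$ on the set $\{\bar\theta \leq 1\}$.
\end{itemize}
By \eqref{eq.bianchi} and \eqref{eq.offshell}, both $\bar T$ and $\bar S$ are then divergence-free.

\begin{remark}
In the vacuum, $\bar\beta$ is only an auxiliary field.
Condition $({\bf V})$ is trivial if $\bar\beta$ is Killing, as for a static star.
It also holds at any physical vacuum boundary, that is, if $d\bar\theta \neq 0$ on $\{\bar\theta = 1\}$.
Indeed, \eqref{eq.star} below shows that the $C^1$ field $\pi(\bar u, \cdot)$ vanishes on this hypersurface.
\end{remark}

An \emph{identification} is a local diffeomorphism $\Psi$ of class $C^1 \cap H^2_{loc}$, from an open subset of $\bar M$ into $M$, which preserves the time orientation and satisfies
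\[ \Psi^\ast (g, U, \mf{D}) = (\bar g, \bar U, 0) . \]

\subsection{The Main Theorems}

\begin{theorem}\label{thm.loc}
Let a weak and a classical solution be defined on the same manifold.
Let $t$ be a smooth function and $p$ a point such that $t(p) = 0$ and $dt(p)$ is positive for $\bar g$.
If the identity map is an identification on $\{t < 0\}$, then there is an identification on a neighborhood of $p$ which equals the identity where $t \leq 0$.
\end{theorem}

By a \emph{past set}, we mean an open set $W$ with $I^-(W) \subseteq W$.

\begin{theorem}\label{thm.glob}
Let $(\bar M, \bar g, \bar Y)$ be a classical solution with a spacelike Cauchy hypersurface $\Sigma$, and let $(M, g, U, \mf{D})$ be a weak solution with $g$ locally Lipschitz.
Then, for every identification $I^-(\Sigma) \to M$, the following hold:
\begin{itemize}
\item There is a largest past set $W \supseteq I^-(\Sigma)$ to which it extends as an identification $\Psi$, and this extension is unique.
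\item Either $W = \bar M$, or there is a future timelike geodesic $\gamma: [0, 1] \to \bar M$, with $\gamma([0, 1)) \subseteq W$, such that $\Psi \circ \gamma$ has no future endpoint in $M$.
\end{itemize}
\end{theorem}

In other words, the identification stops only where $M$ itself has been cut off.
This alternative is necessary, since any open subset of a weak solution is a weak solution.

\subsection{The Cauchy Problem}

Let us relate these statements to initial data.
Suppose that the weak solution is given only on $\{t \geq 0\}$, with the above regularity up to the spacelike boundary $\Sigma = \{t = 0\}$.
It \emph{has the same Cauchy data} as the classical solution if $g = \bar g$ on $\Sigma$, with the same time orientation, and if \eqref{eq.ee} holds in the usual weak form with initial terms.
That is, for all test fields $\varphi$ and $\psi \geq 0$, not necessarily vanishing on $\Sigma$,
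\begin{gather*}
\int_{t > 0} \left[ - a^\mu(g) \partial g \cdot \partial_\mu \varphi + ( b(g)(\partial g, \partial g) - \mf{T} - \mf{D} ) \cdot \varphi \right] = \int_\Sigma a^0(\bar g) \partial \bar g \cdot \varphi , \\
\int_{t > 0} \mf{N} \cdot d\psi = - \int_\Sigma \bar{\mf{N}}^0 \psi , \qquad \int_{t > 0} \mf{S} \cdot d\psi \leq - \int_\Sigma \bar{\mf{S}}^0 \psi .
\end{gather*}
The principal symbol of $\mf{G}$ at $dt$ annihilates all tensors $dt \odot \xi$.
Therefore $a^0(\bar g) \partial \bar g$ is determined by $\bar g|_\Sigma$ and the second fundamental form of $\Sigma$.

These conditions say that we obtain a weak solution by using the classical one on $\{t < 0\}$.
Thus Theorems \ref{thm.loc} and \ref{thm.glob} apply and give Theorem \ref{thm.pre}.

\begin{remark}
Locally, the agreement of the lapse and shift on $\Sigma$ is no restriction.
Suppose that only the induced metrics agree, and let $v$ be the inward vector field along $\Sigma$ with $g(v, \partial_i) = \bar g_{0i}$ and $g(v, v) = \bar g_{00}$.
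Then $v \in C^\sigma \cap H^{1/2}$ for some $\sigma \in (0,1)$.
If $v_t$ is its mollification at scale $t$, then $(t, x') \mapsto (0, x') + t v_t(x')$ is a local diffeomorphism of class $C^{1, \sigma} \cap H^2$, and the pullback of $g$ equals $\bar g$ on $\Sigma$.
\end{remark}

\subsection{Outline of the Proof}\label{sec.outline}

Let $h = g - \bar g$.
We test the Einstein equations against $\Lie_X \bar g$, where $X = e^{-2\tau t} \bar\beta$ and $\tau$ is large, and we add the entropy inequality.
By \eqref{eq.bianchi_lin} and the linearization of \eqref{eq.offshell}, all terms linear in $h$ cancel.
What remains is the relative entropy of the fluid and a quadratic energy for $h$, with errors governed by the regular tensor $\pi$.
The Euler equations of the weak solution are never used.
Section \ref{sec.fluid} bounds the fluid errors by the relative entropy.

The quadratic energy is indefinite.
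In Section \ref{sec.metric}, we show that it becomes coercive once we impose a nonlocal gauge condition and test the Einstein equations a second time, against a uniformly small tensor.
The gauge condition involves only the past and, unlike the wave gauge, loses no H\"older regularity.
Section \ref{sec.proof} combines these estimates, and Section \ref{sec.global} proves Theorem \ref{thm.glob}.

Several ingredients come from earlier work.
Extracting a quadratic energy from the linearized Bianchi identity is a standard device in perturbation theory \cite{ad, hw}, and its positivity on plane waves is due to Isaacson \cite{isa}.
The gauge is built from a conic left inverse of the Killing operator, of the kind found in \cite{imot, res}.
Energy estimates driven by the deformation tensor of a timelike field are used for the curvature in \cite{kr}, and in \cite{shao} the gravitational and matter energies are closed together, as they are here.
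The global argument follows the scheme of \cite{cbg, sbi}.

\section{Pointwise Estimates for the Fluid}\label{sec.fluid}

In this section, all states refer to the metric $\bar g$.
For $U \in \mc{K}(\bar g)$, we define the \emph{relative entropy current} and its source by
\begin{align*}
E &= - (T - \bar T) \bar\beta - \bar\alpha \cdot (N - \bar N) - (S - \bar S) , \\
Z &= (T - \bar T) \cdot \pi + (N - \bar N) \cdot d\bar\alpha .
\end{align*}
Both are affine in $U$.

\subsection{Convexity}

If $U = U(\bar g, Y)$, then \eqref{eq.gibbs} shows that
\begin{equation}\label{eq.taylor} E = \bar P \bar\beta - P \beta - T (\bar\beta - \beta) - (\bar\alpha - \alpha) \cdot N . \end{equation}
This is the remainder at $\bar Y$ of the first order Taylor expansion of $P\beta$ about $Y$.
Inserting the expressions for $T$ and $N$ gives
\begin{equation}\label{eq.E} \bar\theta E = [ w (L - 1) + B ] u + (P - \bar P)(u - \bar u) , \end{equation}
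where $L = -\bar g(u, \bar u)$ and $B = \bar P - P - \partial P(\lambda) \cdot (\bar\lambda - \lambda)$.
These formulas hold for any two states.
The next lemma is essentially in \cite{rs}.

\begin{lemma}\label{thm.convex}
If $\ell$ is positive, then $\chi_\ell(Y) = \ell(P\beta)$ is convex, and its Hessian is positive definite where $P > 0$.
\end{lemma}

\begin{proof}
Suppose $P > 0$ at $Y$.
Letting $\bar Y \to Y$ along a line in \eqref{eq.E}, we find
\[ \theta \, \partial^2 \chi_\ell(\dot Y, \dot Y) = [ w \, \bar g(\dot u, \dot u) + \partial^2 P(\dot\lambda, \dot\lambda) ] \, \ell(u) + 2 (\partial P \cdot \dot\lambda) \, \ell(\dot u) . \]
Since $\dot u$ is orthogonal to $u$, we have $|\ell(\dot u)| \leq c \, \ell(u) \, \bar g(\dot u, \dot u)^{1/2}$ with $c < 1$.
Definiteness now follows from \eqref{eq.causal}.
Finally, a continuous nonnegative function on a segment is convex if it is convex on every interval on which it is positive.
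\end{proof}

\subsection{Control by the Relative Entropy}

Fix a point $p$ of a classical solution, and coordinates for which $dt(p)$ is positive.

\begin{proposition}\label{thm.fluid}
Uniformly at all points near $p$ and for all $U \in \mc{K}(\bar g)$,
\begin{equation}\label{eq.fluid} E^0 \geq 0 , \qquad |U - \bar U| \lesssim E^0 + \sqrt{E^0} , \qquad |Z| \lesssim E^0 . \end{equation}
\end{proposition}

\begin{proof}
The inequalities define a closed convex set of $U$'s, so we may assume that $U = U(\bar g, Y)$.
By \eqref{eq.taylor} and Lemma \ref{thm.convex}, $\ell(E) \geq 0$ for all positive $\ell$.
Thus $E$ lies in the closed future cone, and $|E| \lesssim E^0$.

Let $\ell$ run over a fixed basis of positive covectors, and set
\[ f(Y') = \chi_\ell(Y') - \chi_\ell(Y) - \partial\chi_\ell(Y)(Y' - Y) \geq 0 . \]
On a ball of fixed radius $r_0$ about $\bar Y$, the gradient of $f$ is Lipschitz, uniformly in $Y$.
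For a polytrope, this is because $\kappa \geq 2$.
Hence
\[ 0 \leq f(\bar Y) - r |\partial f(\bar Y)| + C r^2 , \qquad 0 < r \leq r_0 . \]
Here $f(\bar Y) = \ell(E)$, while by \eqref{eq.gibbs} the gradient $\partial f(\bar Y)$ is the contraction of $\ell$ with $(\bar T - T, \bar N - N)$.
Optimizing in $r$ bounds $T - \bar T$ and $N - \bar N$ as claimed.
The bound for $S - \bar S$ then follows from the definition of $E$.

To estimate $Z$, consider first a point at which $\bar P > 0$, and use coordinates with $\partial \bar g = 0$ there.
With $\chi^\mu = P\beta^\mu$, we have $Z = [\partial_Y \chi^\mu(Y) - \partial_Y \chi^\mu(\bar Y)] \cdot \partial_\mu \bar Y$.
The Hessian of $\chi^\mu$ is symmetric, and $\bar T$ and $\bar N$ are divergence-free, so
\begin{equation}\label{eq.crit} \partial_Y Z |_{Y = \bar Y} = \partial_\mu [ \partial_Y \chi^\mu(\bar Y) ] = 0 . \end{equation}

{\it Case 1: $\bar P(p) > 0$.}
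After decreasing $r_0$, Lemma \ref{thm.convex} and Taylor's formula give $E^0 \gtrsim \min(|Y - \bar Y|^2, r_0^2)$.
If $|Y - \bar Y| \leq r_0$, then $|Z| \lesssim |Y - \bar Y|^2$ by \eqref{eq.crit}.
Otherwise $E^0 \gtrsim 1$, and $|Z| \lesssim |U - \bar U| \lesssim E^0$.

{\it Case 2: $\bar P(p) = 0$.}
The fluid is a polytrope, and we may assume $\bar\theta \leq 3/2$.
Let $y = \bar\theta - 1$.
From $w = \theta s = s + \kappa P$ and $y \bar s = \kappa \bar P$, we obtain
\begin{equation}\label{eq.B} 0 \leq B = (\kappa - 1)(P - \bar P) - y (s - \bar s) . \end{equation}
Write $u = L \bar u + v$, with $v$ orthogonal to $\bar u$, and put $\varrho^2 = \bar g(v, v) = L^2 - 1$.
Contracting \eqref{eq.E} with $\bar u$, and using $s \leq w$ and $L - 1 \leq \varrho^2/2$, we find
\begin{equation}\label{eq.lower} E^0 \gtrsim -\bar\theta \, \bar g(E, \bar u) = B + w \varrho^2 - \bar\theta s (L - 1) \geq B + \tfrac{1}{4} w \varrho^2 . \end{equation}
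On the other hand, with $\varpi = \kappa \, \pi(\bar u, \bar u) + \trace \pi$,
\[ Z = (s - \bar s) \, \pi(\bar u, \bar u) + (P - \bar P) \varpi + 2 w L \, \pi(\bar u, v) + O(w \varrho^2) . \]
At points where $y > 0$, equation \eqref{eq.crit} therefore reads
\begin{equation}\label{eq.star} \pi(\bar u, v) = 0 \text{ for all } v \perp \bar u , \qquad \pi(\bar u, \bar u) = - \frac{y \varpi}{\kappa - 1} . \end{equation}
By \eqref{eq.B}, this gives $Z = \varpi B / (\kappa - 1) + O(w \varrho^2)$.
At points where $y \leq 0$, we have $B = (\kappa - 1) P + |y| s$ and $|y| < 1$, so ({\bf V}) yields
\[ |Z| \lesssim |y| s + P + |y| w (1 + \varrho^2) + w \varrho^2 \lesssim B + w \varrho^2 . \]
In both cases, \eqref{eq.lower} completes the proof.
\end{proof}

\section{Weighted Estimates for the Metric}\label{sec.metric}

In this section, we work on $(\R^d, m)$, move indices with $m$, and fix $0 < \sigma < 1$.
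For $\tau \geq 1$ and $\omega \in \R^d$, let $\zeta = \tau \, dt + i\omega$ and $\hat f(\zeta) = \int e^{-\zeta \cdot x} f$.
By Plancherel's theorem,
\[ \|f\|_{j, \tau}^2 := \sum_{l \leq j} \tau^{2(j - l)} \int e^{-2\tau t} |\partial^l f|^2 \simeq \int |\zeta|^{2j} |\hat f(\zeta)|^2 \, d\omega . \]
We normalize $d\omega$ so that equality holds for $j = 0$.
All constants are independent of $\tau$.

\subsection{The Conic Operator}

Let $J = \{v : |v'| \leq v^0\}$.
Fix a smooth function $\phi$ with integral $1$, supported in $J \cap \{1 \leq v^0 \leq 2\}$.
For a compactly supported symmetric $2$-tensor $h$, define
\[ (\mc{C} h)_\rho(x) = \int_0^\infty \! \int r \, v^\mu v^\nu \left( \partial_\mu h_{\nu\rho} - \tfrac{1}{2} \partial_\rho h_{\mu\nu} \right)(x - r v) \, \phi(v) \, dv \, dr . \]
An integration by parts in $v$ turns this into
\[ \mc{C} h = \int_0^\infty \Theta_r \ast h \, dr , \qquad \Theta_r(x) = r^{-d} \Theta(x / r) , \]
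where $\Theta$ is smooth, matrix-valued, and supported in $\supp \phi$.
We use this form when $h$ is only continuous.

\begin{lemma}\label{thm.conic}
The operator $\mc{C}$ has the following properties:
\begin{itemize}
\item We have $\supp \mc{C} h \subseteq \supp h + J$, and $\mc{C}(\Lie_\xi m) = \xi$ for all $\xi \in C^1_c$.
\item We have $\widehat{\mc{C} h}(\zeta) = \mc{C}(\zeta) \hat h(\zeta)$, where
\begin{equation}\label{eq.symbol} |\mc{C}(\zeta)| \leq C_0 |\zeta|^{-1} , \qquad \mc{C}(\zeta)(\zeta \odot \xi) = \xi . \end{equation}
In particular, $\|\mc{C} h\|_{2, \tau} \lesssim \|h\|_{1, \tau}$.
\item If $h$ is supported in $\{t \geq 0\}$, then $\|\mc{C} h\|_{C^{1, \sigma}(\{t \leq 2\})} \lesssim \|h\|_{C^\sigma}$.
\end{itemize}
\end{lemma}

\begin{proof}
The support property is clear.
If $h = \Lie_\xi m$ with $\xi$ smooth, then the $r$-integral in the definition is $\int_0^\infty r \, \partial_r^2 [\xi(x - rv)] \, dr = \xi(x)$.
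The general case follows by approximation.

Next, $\mc{C}(\zeta) = \int_0^\infty \hat\Theta(r\zeta) \, dr$.
Since $|e^{-r\zeta \cdot v}| \leq 1$ on $\supp \Theta$, integration by parts gives $|\hat\Theta(r\zeta)| \lesssim (1 + r|\zeta|)^{-2}$.
Together with the first property, this proves \eqref{eq.symbol}.

In the last statement, only $r \leq 2$ contributes, and $|\partial^j (\Theta_r \ast h)| \lesssim r^{\sigma - j} \|h\|_{C^\sigma}$ for $j = 1, 2$.
To compare $\partial \mc{C} h$ at two points a distance $\varrho$ apart, use $j = 1$ for $r \leq \varrho$ and $j = 2$ for $r \geq \varrho$.
\end{proof}

\subsection{The Quadratic Energy}

The linear and quadratic Taylor terms of $\mf{G}(m + h)$ are
\[ \mf{G}_1 h = \partial_\mu [a^\mu(m) \partial h] , \qquad \mf{G}_2(h) = \partial_\mu [ ((a^\mu)'(m) h) \partial h ] + b(m)(\partial h, \partial h) . \]
Fix a constant positive covector $\ell$.
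For compactly supported $h \in H^1$, define
\begin{equation}\label{eq.energy} \mc{E}_\tau(h) = - \langle \mf{G}_2(h), e^{-2\tau t} dt \otimes \ell \rangle = \int \mc{E}(\zeta)[\hat h(\zeta)] \, d\omega . \end{equation}
Here $\mc{E}(\zeta)$ is a Hermitian form, whose coefficients are homogeneous quadratic polynomials in $(\tau, \omega)$.
Let $\mf{G}_1(\zeta)$ be the symbol of $\mf{G}_1$.

\begin{lemma}\label{thm.wave}
Let $\zeta = \tau \, dt + i\omega \neq 0$, with $\tau \geq 0$, and let $A$ be a complex symmetric tensor with $\mf{G}_1(\zeta) A = 0$.
Then, either $A = \zeta \odot \xi$ for some $\xi$, or $\mc{E}(\zeta)[A] > 0$.
\end{lemma}

\begin{proof}
Since $d \geq 3$, the linearized Ricci tensor also vanishes:
\[ (\zeta^\mu \zeta_\mu) A = \zeta \odot v , \qquad v_\mu = \zeta^\nu A_{\nu\mu} - \tfrac{1}{2} (\trace A) \zeta_\mu . \]
If $\zeta^\mu \zeta_\mu \neq 0$, we are done.
Otherwise $(\tau + i\omega_0)^2 = -|\omega'|^2$, so that $\tau = 0$, $\omega$ is null, and $v = 0$.
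Now $\mc{E}(\zeta)$ has real coefficients, and we can treat the real and imaginary parts of $A$ separately.
So let $A$ be real.

The value $\mc{E}(\zeta)[A]$ is $-2$ times the mean of $\mf{G}_2(h) \cdot (dt \otimes \ell)$ for $h = A \sin(\omega \cdot x)$.
As the linearized Ricci tensor of $h$ vanishes, $\mf{G}_2(h)$ is the trace reversal of the second order Ricci tensor.
Modulo derivatives, which have mean zero, the latter is
\[ \Gamma^\rho_{\rho\iota} \Gamma^\iota_{\mu\nu} - \Gamma^\rho_{\mu\iota} \Gamma^\iota_{\nu\rho} , \qquad \Gamma^\rho_{\mu\nu} = \tfrac{1}{2} ( \omega_\mu A^\rho_\nu + \omega_\nu A^\rho_\mu - \omega^\rho A_{\mu\nu} ) \cos(\omega \cdot x) . \]
Using $v = 0$, the two products are $\frac{1}{4} \omega_\mu \omega_\nu \cos^2(\omega \cdot x)$ multiplied by $(\trace A)^2$ and by $A^{\rho\iota} A_{\rho\iota} + \frac{1}{2} (\trace A)^2$, respectively.
Since $\omega \otimes \omega$ is traceless,
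\[ \mc{E}(\zeta)[A] = \tfrac{1}{4} \, \omega^0 \, (\omega^\nu \ell_\nu) \left[ A^{\rho\iota} A_{\rho\iota} - \tfrac{1}{2} (\trace A)^2 \right] . \]
The factor $\omega^0 (\omega^\nu \ell_\nu)$ is positive, because both $dt$ and $\ell$ are positive.

Complete the null vector $\omega^\sharp$ to a null frame, with orthonormal spacelike vectors $e_1, \ldots, e_{d-2}$.
The condition $v = 0$ implies that $A(\omega^\sharp, \cdot)$ vanishes on $\ker \omega$, and that the bracket above equals $\sum_{i, j} A(e_i, e_j)^2$.
If this sum is zero, then $A$ vanishes on $\ker \omega \times \ker \omega$, which is the first alternative.
\end{proof}

\subsection{Coercivity}

\begin{proposition}\label{thm.garding}
Let $h \in C^\sigma \cap H^1$ have compact support, and let $\tau \geq 1$.
Then, there is a continuous symmetric $2$-tensor $z$ such that
\begin{gather}
\label{eq.z} \|z\|_{L^\infty} \lesssim \|h\|_{C^\sigma} , \qquad \|z\|_{1, \tau} \lesssim \|h\|_{1, \tau} , \\
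\label{eq.garding} c \|h\|_{1, \tau}^2 \leq \mc{E}_\tau(h) + \langle \mf{G}_1 h, e^{-2\tau t} z \rangle + C \|\mc{C} h\|_{2, \tau}^2 .
\end{gather}
The constants $c, C > 0$ depend only on $\ell$ and $\phi$.
\end{proposition}

\begin{proof}
Consider the compact set of triples $(\zeta, A, Q)$ with $\tau \geq 0$ and $|\zeta| = |A| = 1$, where $Q$ is a linear map with $|Q| \leq C_0$ and $Q(\zeta \odot \xi) = \xi$ for all $\xi$.
By Lemma \ref{thm.wave}, $\mc{E}(\zeta)[A] > 0$ wherever $|\mf{G}_1(\zeta) A|^2 + |Q A|^2$ vanishes on this set.
Adding a large multiple of the latter function to $\mc{E}$ therefore gives a positive function.
By homogeneity and \eqref{eq.symbol}, for $\tau \geq 1$,
\begin{equation}\label{eq.finsler} c |\zeta|^2 |A|^2 \leq \mc{E}(\zeta)[A] + C_1 |\zeta|^{-2} |\mf{G}_1(\zeta) A|^2 + C_1 |\zeta|^4 |\mc{C}(\zeta) A|^2 . \end{equation}

With $\Delta$ the Euclidean Laplacian of $\R^d$, define componentwise
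\[ z = 16 C_1 \int_0^\infty e^{-4\tau^2 r} e^{r\Delta} \mf{G}_1 h \, dr . \]
The bound $|\partial^2 e^{r\Delta} h| \lesssim r^{\sigma/2 - 1} \|h\|_{C^\sigma}$ shows that $z$ is continuous and gives the first estimate in \eqref{eq.z}.
Moreover,
\[ \hat z = 16 C_1 \, q^{-1} \mf{G}_1(\zeta) \hat h , \qquad q = 3\tau^2 + |\omega|^2 - 2i\tau\omega_0 . \]
Since $|\zeta|^2 \leq \operatorname{Re} q \leq |q| \leq 4 |\zeta|^2$, the second estimate follows, and $16 \operatorname{Re} q^{-1} \geq |\zeta|^{-2}$.
Setting $A = \hat h(\zeta)$ in \eqref{eq.finsler} and integrating in $\omega$ proves \eqref{eq.garding}.
\end{proof}

\section{Local Uniqueness}\label{sec.proof}

We now prove Theorem \ref{thm.loc}.
There will be a small parameter $\delta$ and a large parameter $\tau$.
Constants may depend on the two solutions and on $P$.
They never depend on $\tau$, and they depend on $\delta$ only when written $C_\delta$.

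\subsection{Localization}

Choose coordinates centered at $p$ such that $\bar g(p) = m$ and $x^0$ is a positive multiple of $t$.
Replace $x^0$ by $x^0 + |x'|^2$, and from now on let $t$ denote this new coordinate.
The two solutions then agree outside the paraboloid
\[ \Pi = \{ t \geq |x'|^2 \} . \]
Fix $0 < \sigma \leq 1/3$ such that $g \in C^{2\sigma}$ near $p$, and set
\[ \epsilon = \delta^\sigma , \quad V = \{ |t| < 4\delta, \ |x'| < 3\sqrt\delta \} , \quad V' = \{ |t| < 6\delta, \ |x'| < 4\sqrt\delta \} . \]

Cut off $\bar g - m$ at distance comparable to $\sqrt\delta$ from $p$, and cut off $g - \bar g$ between $t = 6\delta$ and $t = 7\delta$.
This produces metrics $\bar g_\ast$ and $g_\ast$ on $\R^d$ with the following properties:
\begin{itemize}
\item They agree with $\bar g$ and $g$ on $V'$, and $g_\ast - \bar g_\ast$ is supported in $\Pi \cap \{t \leq 7\delta\}$.
\item Both $\bar g_\ast - m$ and $g_\ast - m$ are compactly supported, lie in $H^1$, and have $C^\sigma$ norm $O(\epsilon)$.
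\end{itemize}
The last bound follows by interpolation.
Indeed, $\bar g_\ast - m$ is $O(\sqrt\delta)$ and uniformly Lipschitz, while $g_\ast - \bar g_\ast$ is $O(\delta^{2\sigma})$ and bounded in $C^{2\sigma}$.

Define the compact set
\[ \Pi_\ast = [ (\Pi \cap \{t \leq 7\delta\}) + J ] \cap \{t \leq 2\} . \]
If $x \in \Pi$, $v \in J$, and $t + v^0 \leq 7\delta$, then $|x' + v'|^2 \leq t + (2\sqrt{7\delta} + 7\delta) v^0$.
Hence $\Pi_\ast \cap V \subseteq \Pi$ for small $\delta$.

\subsection{Construction of the Gauge}

\begin{proposition}\label{thm.gauge}
For small $\delta$, there is a vector field $\xi \in H^2$, supported in $\Pi_\ast$ and with $\|\xi\|_{C^{1, \sigma}} \lesssim \epsilon$, such that $\Psi = \mathrm{id} + \xi$ is a diffeomorphism and
\[ h = \Psi^\ast g_\ast - \bar g_\ast \in H^1 \]
is supported in $\Pi_\ast$, has $\|h\|_{C^\sigma} \lesssim \epsilon$, and satisfies $\mc{C} h = 0$ on $\{t < 1\}$.
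\end{proposition}

\begin{proof}
Let $\xi$ be supported in $\Pi_\ast$, with $\|\xi\|_{C^{1, \sigma}} \leq 1/2$.
Then $\Psi = \mathrm{id} + \xi$ is a bi-Lipschitz diffeomorphism, and
\begin{align*}
F(\xi) &:= \Psi^\ast g_\ast - \bar g_\ast - \Lie_\xi m \\
&= m(\partial\xi, \partial\xi) + ((g_\ast - m) \circ \Psi)(\partial\Psi, \partial\Psi) - (\bar g_\ast - m)
\end{align*}
is supported in $\Pi_\ast$.
Let $\eta_0(t)$ be a smooth cutoff, equal to $1$ for $t \leq 1$ and to $0$ for $t \geq 2$, and set $\mc{F}(\xi) = -\eta_0 \, \mc{C} F(\xi)$.
By Lemma \ref{thm.conic}, with $\tau = 1$, this field is supported in $\Pi_\ast$, and
\begin{align*}
\|\mc{F}(\xi)\|_{C^{1, \sigma}} &\leq C_2 ( \epsilon + \|\xi\|_{C^{1, \sigma}}^2 ) , \\
\|\mc{F}(\xi)\|_{H^2} &\leq C_2 ( \epsilon + \|\xi\|_{C^{1, \sigma}} ) \|\xi\|_{H^2} + C_\delta .
\end{align*}
For small $\delta$, the map $\mc{F}$ thus preserves the set of fields supported in $\Pi_\ast$ with $\|\xi\|_{C^{1, \sigma}} \leq 2 C_2 \epsilon$ and $\|\xi\|_{H^2} \leq 2 C_\delta$.
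This set is convex and compact in $C^1$.
If $\xi_j \to \xi$ in it, then $F(\xi_j) \to F(\xi)$ and $\mc{F}(\xi_j) \to \mc{F}(\xi)$ uniformly, and by compactness the latter convergence holds in $C^1$.

Schauder's theorem now provides a fixed point $\xi$.
For it, $h = \Lie_\xi m + F(\xi)$ has the stated bounds, and $\mc{C} h = \xi + \mc{C} F(\xi)$ vanishes for $t < 1$.
\end{proof}

Since $\xi$ vanishes for $t \leq 0$, we have $|\xi| \leq |t|/2$, and so $\Psi(V) \subseteq V'$.
We replace the weak solution by its pullback under $\Psi$, keeping the same notation.
On $V$, we then have $g = \bar g + h$, the two solutions still agree outside $\Pi$, and
\begin{equation}\label{eq.small} |h| + |\bar g - m| + |\bar\beta - \bar\beta(p)| \lesssim \epsilon . \end{equation}

\subsection{The Relative Entropy Inequality}

The two fluids refer to different metrics.
To compare them, let
\[ \Lambda(h) = (I + \bar g^{-1} h)^{-1/2} , \]
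defined by its power series.
This matrix is $\bar g$-self-adjoint, so $g(\Lambda v, \Lambda v) = \bar g(v, v)$.
It therefore maps $\mc{K}(\bar g)$ onto $\mc{K}(g)$.
Let $U' \in \mc{K}(\bar g)$ be the preimage of $U$, and let $\mf{U}'$ be its density with respect to $\bar g$.
Then
\[ \mf{U} = \mc{M}(h) \mf{U}' , \]
where the matrix $\mc{M}(h)$ depends smoothly on $\bar g$ and $h$, and $\mc{M}(0) = I$.
If $\mc{M}_1(h)$ is its linear part, then
\begin{equation}\label{eq.expand} \mf{U} - \bar{\mf{U}} = (\mf{U}' - \bar{\mf{U}}) + \mc{M}_1(h) \bar{\mf{U}} + O( |h|^2 + |h| |U' - \bar U| ) . \end{equation}
From now on, $E$ and $Z$ are evaluated at $U'$.
We also set
\[ \mc{R} = \mf{G}(g) - \mf{G}(\bar g) - \mf{G}'(\bar g) h . \]

\begin{proposition}\label{thm.rei}
Let $0 \leq \psi \in C^\infty_c(V)$, $X = \psi \bar\beta$, and $\varphi = \frac{1}{2} \Lie_X \bar g$.
Then,
\begin{align}
\label{eq.rei} \langle \mc{R}, \varphi \rangle &\geq \int [ \psi Z - d\psi(E) ] \, |\det \bar g|^{1/2} + \int \mf{D} \cdot \varphi \\
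\notag &\qquad - C \int (\psi + |d\psi|) ( |h|^2 + |h| |U' - \bar U| ) .
\end{align}
\end{proposition}

\begin{proof}
Consider the linear functional
\[ \mc{I}[\mf{U}] = \int [ \mf{T} \cdot \varphi + \mf{N} \cdot d(\psi\bar\alpha) + \mf{S} \cdot d\psi ] . \]
By the Einstein equations and \eqref{eq.bianchi_lin},
\[ \langle \mc{R}, \varphi \rangle = \int (\mf{T} - \bar{\mf{T}} + \mf{D}) \cdot \varphi + \frac{1}{2} \int \bar{\mf{T}} \cdot \Lie_X h . \]
The other two relations in \eqref{eq.ee} give $\int (\mf{N} - \bar{\mf{N}}) \cdot d(\psi\bar\alpha) = 0$ and $\int (\mf{S} - \bar{\mf{S}}) \cdot d\psi \leq 0$.
Hence
\begin{equation}\label{eq.rei_pre} \langle \mc{R}, \varphi \rangle \geq \mc{I}[\mf{U} - \bar{\mf{U}}] + \int \mf{D} \cdot \varphi + \frac{1}{2} \int \bar{\mf{T}} \cdot \Lie_X h . \end{equation}

We claim that the terms linear in $h$ cancel:
\begin{equation}\label{eq.cancel} \mc{I}[\mc{M}_1(h) \bar{\mf{U}}] + \frac{1}{2} \int \bar{\mf{T}} \cdot \Lie_X h = 0 . \end{equation}
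By density, it suffices to prove this for an arbitrary smooth $h$.
For small $r$, apply \eqref{eq.offshell} to the metric $\bar g + r h$ and the state $(\beta_r, \bar\alpha)$, where $\beta_r = \Lambda(rh) \bar\beta$.
The corresponding densities are exactly $\mc{M}(rh) \bar{\mf{U}}$, and hence are smooth in $r$ even at the vacuum.
The derivative of \eqref{eq.offshell} at $r = 0$ is the left-hand side of \eqref{eq.cancel} plus $\frac{1}{2} \int \bar{\mf{T}} \cdot \Lie_{\psi\dot\beta} \bar g$, where $\dot\beta = \partial_r \beta_r |_{r = 0}$.
The latter integral vanishes by \eqref{eq.bianchi}, which proves the claim.

Finally, by the definitions of $E$ and $Z$,
\[ \mc{I}[\mf{U}' - \bar{\mf{U}}] = \int [ \psi Z - d\psi(E) ] \, |\det \bar g|^{1/2} . \]
Inserting \eqref{eq.expand} and \eqref{eq.cancel} into \eqref{eq.rei_pre} yields \eqref{eq.rei}.
\end{proof}

\subsection{The Weighted Estimates}

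Let $V_0 = V \cap \{t < 2\delta\}$.
Fix $0 \leq \eta \in C^\infty_c(V)$, equal to $1$ near $\Pi \cap \{t \leq 2\delta\}$, and take $\psi = \eta e^{-2\tau t}$.
Let $\bar\ell = -\bar g(\bar\beta, \cdot)$, and define $\mc{E}_\tau$ by \eqref{eq.energy} with $\ell = \bar\ell(p)$.
We will estimate the finite quantities
\[ \mc{H} = \int_{V_0} e^{-2\tau t} ( E^0 + |\mf{D}| ) , \qquad \mc{A} = \|h\|_{1, \tau}^2 + \mc{H} . \]
We write $\Err$ for any quantity bounded by $C_\delta \tau^4 e^{-4\tau\delta}$.
Note that $\|f\|_{0, \tau} \leq \tau^{-1} \|f\|_{1, \tau}$.

\begin{proposition}\label{thm.first}
For small $\delta$ and all $\tau \geq 1$,
\[ \mc{E}_\tau(h) + c \mc{H} \leq C (\epsilon + \tau^{-1}) \mc{A} + \Err . \]
\end{proposition}

\begin{proof}
In \eqref{eq.energy} and \eqref{eq.rei}, the region $\{t \geq 2\delta\}$ contributes only $\Err$.
The rest of each integrand is supported in $\Pi \cap V_0$.
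Near this set,
\[ d\psi = -2\tau e^{-2\tau t} dt , \qquad \varphi = e^{-2\tau t} ( \tau \, dt \odot \bar\ell + \pi ) . \]
Let $\varphi_0 = \tau e^{-2\tau t} dt \odot \ell$.
Since $\bar\ell$ and $\pi$ are $C^1$, \eqref{eq.small} gives
\[ |\varphi - \varphi_0| + \tau^{-1} |\partial (\varphi - \varphi_0)| \lesssim \tau (\epsilon + \tau^{-1}) e^{-2\tau t} . \]
Taylor expansion of \eqref{eq.G} shows that $\mc{R} - \mf{G}_2(h) = \partial_\mu f^\mu + f$, where
\[ |f^\mu| \lesssim \epsilon |h| |\partial h| + |h|^2 , \qquad |f| \lesssim \epsilon |\partial h|^2 + |h| |\partial h| + |h|^2 . \]
As $\langle \mf{G}_2(h), \varphi_0 \rangle = -2\tau \mc{E}_\tau(h)$, we conclude that
\begin{equation}\label{eq.left} \langle \mc{R}, \varphi \rangle \leq -2\tau \mc{E}_\tau(h) + C \tau (\epsilon + \tau^{-1}) \|h\|_{1, \tau}^2 + \Err . \end{equation}

We turn to the right-hand side of \eqref{eq.rei}.
There is $c_0 > 0$ such that, for small $\delta$, all the covectors $dt \pm c_0 \, dx^\mu$ and $\bar\ell \pm c_0 \, dx^\nu$ are positive for $g$ on $V$.
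Adding the resulting inequalities for $\mf{D}$ in pairs gives $c_0^2 |\mf{D}^{\mu\nu}| \leq \mf{D}(dt, \bar\ell)$.
By Proposition \ref{thm.fluid}, the first two terms on the right of \eqref{eq.rei} are therefore at least $(c\tau - C) \mc{H} - \Err$.
By the same proposition, the integral in the last term is at most
\[ C \tau \int_{V_0} e^{-2\tau t} \left( |h|^2 + \epsilon E^0 + |h| \sqrt{E^0} \right) + \Err \leq C \tau (\epsilon + \tau^{-1}) \mc{A} + \Err . \]
Combine these bounds with \eqref{eq.left} and divide by $2\tau$.
\end{proof}

\begin{proposition}\label{thm.second}
If $z$ is the tensor given by Proposition \ref{thm.garding}, then
\[ |\langle \mf{G}_1 h, e^{-2\tau t} z \rangle| \leq C (\epsilon + \tau^{-1}) \mc{A} + \Err . \]
\end{proposition}

\begin{proof}
By \eqref{eq.G}, \eqref{eq.small}, and the Einstein equations, we have on $V$ that
\[ \mf{G}_1 h = \mf{T} - \bar{\mf{T}} + \mf{D} + \partial_\mu f^\mu + f , \]
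where now
\[ |f^\mu| \lesssim \epsilon |\partial h| + |h| , \qquad |f| \lesssim |\partial h|^2 + |\partial h| + |h| . \]
Moreover, $|\mf{T} - \bar{\mf{T}}| \lesssim E^0 + \sqrt{E^0} + |h|$ by \eqref{eq.fluid} and \eqref{eq.expand}.
We test this equation against $\psi z \in C^0_c \cap H^1$.
On $V_0$, the terms are handled as follows, using \eqref{eq.z}:
\begin{itemize}
\item For $E^0$, $|\mf{D}|$, and $|\partial h|^2$, the bound $\|z\|_{L^\infty} \lesssim \epsilon$ gives $O(\epsilon \mc{A})$.
\item For $\sqrt{E^0}$, $|\partial h|$, and $|h|$, the bound $\|z\|_{0, \tau} \lesssim \tau^{-1} \mc{A}^{1/2}$ gives $O(\tau^{-1} \mc{A})$.
\item For $f^\mu$, the bound $\|z\|_{1, \tau} \lesssim \mc{A}^{1/2}$ gives $O((\epsilon + \tau^{-1}) \mc{A})$.
\end{itemize}
There remain the integrals over $\{t \geq 2\delta\}$, including $\langle \mf{G}_1 h, (1 - \eta) e^{-2\tau t} z \rangle$.
By the same estimates for $z$, these are at most $\Err + \Err^{1/2} \mc{A}^{1/2} \leq \epsilon \mc{A} + \Err$.
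\end{proof}

\subsection{Completion of the Proof}

Since $\mc{C} h$ vanishes for $t < 1$, Lemma \ref{thm.conic} gives
\[ \|\mc{C} h\|_{2, \tau}^2 \leq \tau^4 e^{-2(\tau - 1)} \|\mc{C} h\|_{2, 1}^2 = \Err . \]
Combining \eqref{eq.garding} with Propositions \ref{thm.first} and \ref{thm.second}, we obtain
\[ \mc{A} \leq C (\epsilon + \tau^{-1}) \mc{A} + \Err . \]
Fix $\delta$ so small that $C\epsilon \leq 1/4$.
Then $\mc{A} \leq C_\delta \tau^4 e^{-4\tau\delta}$ for all large $\tau$.
For any $\delta' < 2\delta$, it follows that
\[ \int_{V \cap \{t < \delta'\}} ( |h|^2 + E^0 + |\mf{D}| ) \leq e^{2\tau\delta'} \mc{A} \to 0 \qquad \text{as } \tau \to \infty . \]
Thus $h$, $E^0$, and $\mf{D}$ vanish on $V_0$, and \eqref{eq.fluid} gives $U = U' = \bar U$ there.
In terms of the original weak solution, $\Psi|_{V_0}$ is an identification.
It is the identity outside the interior of $\Pi$, so Theorem \ref{thm.loc} is proved.

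\section{Global Uniqueness}\label{sec.global}

We now prove Theorem \ref{thm.glob}.
Causality theory is needed only for the $C^2$ metric $\bar g$.
We use that on $\bar M$ the causal relation is closed, the sets $J^+(\Sigma) \cap J^-(q)$ are compact, and the Lorentzian distance is continuous and realized by geodesics; see \cite{ming}.

\subsection{The Maximal Identification}

In coordinates, any identification satisfies the transformation law
\begin{equation}\label{eq.chris} \partial_\mu \partial_\nu \Psi = \bar\Gamma^\rho_{\mu\nu} \, \partial_\rho \Psi - (\Gamma \circ \Psi)(\partial_\mu \Psi, \partial_\nu \Psi) \end{equation}
almost everywhere.
Since $g$ is locally Lipschitz, $\Psi$ is locally $C^{1, 1}$.

Suppose two identifications agree to first order at a point.
Near it, $\Psi_2^{-1} \circ \Psi_1$ is an isometry of $\bar g$, which is $C^2$ by the same law.
It preserves geodesics, and hence is the identity near that point.
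It follows that $\Psi_1 = \Psi_2$ on the whole connected component.

Every point of a past set is joined to $I^-(\Sigma)$ by a past timelike curve within that set.
Thus any two extensions to past sets agree on their overlap.
Their union is the desired maximal extension $\Psi: W \to M$.

\subsection{A Spacelike Boundary Point}

Suppose that $F = \bar M \setminus W$ is nonempty.

\begin{lemma}\label{thm.point}
There are a point $p \in F$ and coordinates centered at $p$, with $\bar g(p) = m$ and $dt(p)$ positive, such that $\{t < 0\} \subseteq W$ near $p$.
\end{lemma}

\begin{proof}
Fix $q \in I^+(F)$.
The Lorentzian distance to $q$ attains a positive maximum on the compact set $F \cap J^-(q)$, at some point $p$.
Take a maximizing geodesic from $p$ to $q$.
Using a cutoff in a chart, deform it so that it starts at a nearby point $x$, and let $l(x)$ be the length of the resulting timelike curve.
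Then $l$ is $C^2$, and $-dl(p)$ is positive by the first variation formula.
By the choice of $p$, any $x$ with $l(x) > l(p)$ lies in $W$.
For large $C$, the smooth function $-dl(p)(x - p) + C|x - p|^2$ is at least $l(p) - l(x)$ near $p$.
We take $t$ to be a positive multiple of it.
\end{proof}

\subsection{Completion of the Proof}

Let $\gamma: [0, 1] \to \bar M$ be a short future timelike geodesic ending at $p$, so that $\gamma([0, 1)) \subseteq W$.
Suppose that $\Psi \circ \gamma$ has an endpoint in $M$, and fix a chart about that endpoint.
Being causal, $\Psi \circ \gamma$ has finite Euclidean length near its end.
There, \eqref{eq.chris} gives
\[ |(\partial\Psi \circ \gamma)'| \lesssim ( |\gamma'| + |(\Psi \circ \gamma)'| ) \, |\partial\Psi \circ \gamma| . \]
Indeed, the integrated form of this inequality holds for almost every small translate of a compact piece of $\gamma$, and it passes to the limit because $\Psi$ is $C^1$.
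By Gr\"onwall's inequality, $\partial\Psi$ is bounded along $\gamma$.

Next, $|\partial^2 \Psi| \lesssim |\partial\Psi| + |\partial\Psi|^2$ as long as $\Psi$ remains in a compact part of the chart.
We integrate this along straight segments in $\{t < 0\}$ issuing from $\gamma(r)$, with $r$ close to $1$.
This shows that on a small half-ball $\{|x| < r_1, \ t < 0\}$, the map $\Psi$ stays in the chart and has bounded first and second derivatives.
It therefore extends from the half-ball to a $C^{1, 1}$ map near $p$.
The differential of this map at $p$ is a linear isometry, so the map is a local diffeomorphism.

Pull back the weak solution by this map and apply Theorem \ref{thm.loc}.
We obtain an identification $\Psi'$ on a small coordinate cylinder $O$ about $p$, with $\Psi' = \Psi$ on $O \cap \{t < 0\}$.
Each point of $W \cap O$ is joined to $\{t < 0\}$ by a vertical timelike segment in $W \cap O$.
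Hence $\Psi' = \Psi$ on all of $W \cap O$.

Finally, $F \cap J^-(p) = \{p\}$, since every past causal curve from $p$ immediately enters the past set $W$.
As $p'$ decreases to $p$ along the $t$-axis, the compact sets $F \cap J^-(p')$ thus decrease to $\{p\}$.
For some $p' \in I^+(p)$, we therefore have $I^-(p') \subseteq W \cup O$.
Then $\Psi$ extends to the past set $W \cup I^-(p')$, which contains $p$.
This contradicts the maximality of $W$.
Hence $\Psi \circ \gamma$ has no endpoint, and Theorem \ref{thm.glob} is proved.

\end{document}
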